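\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{purity}}
\newtheorem*{thmB}{Theorem \ref{oka}}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}_K^S}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Purity of strong approximation]{Strong approximation over complex, real and $p$-adic function fields is pure}
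\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over $\C$, over $\R$, or over a $p$-adic field, and let $X$ be a smooth variety over $K$ that satisfies strong approximation off a finite set $S$ of places. We prove that the complement in $X$ of any closed subset of codimension at least two again satisfies strong approximation off $S$. No assumption is made on the geometry of $X$. This settles the function field form of Wittenberg's purity question, posed by Boughattas in 2022.
\end{abstract}

\maketitle

\section{Introduction}

The following problem appears as Question 1.4 in a paper of Boughattas \cite{Bo}. It is the geometric form of a question that Wittenberg raised over number fields \cite[Question 2.11]{Wi}.

\begin{question}\label{mainquestion}
Let $K$ be the function field of a complex curve, let $S$ be a finite set of places of $K$, and let $X$ be a smooth variety over $K$ satisfying strong approximation off $S$. If $Z\subset X$ is closed of codimension at least two, does $X-Z$ satisfy strong approximation off $S$?
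\end{question}

Divisors must be excluded. The affine line satisfies strong approximation off every nonempty $S$, while Colliot-Th\'el\`ene \cite{CT} has shown that $\G_m$ over $\C(t)$ does not.

Boughattas answers Question~\ref{mainquestion} positively, with $S$ nonempty, for two families of varieties. The first consists of the homogeneous spaces of semisimple groups, for which strong approximation was proved in \cite{CT}. The second consists of the affine complete intersections of low degree treated by Chen and Zhu \cite{CZ}. Over number fields, purity theorems (with the Brauer--Manin obstruction where appropriate) are known for affine space \cite{CX,We}, for many simply connected groups \cite{CLX,CH}, for toric varieties with only constant regular functions \cite{WXZ}, for complete intersections of large dimension \cite{Zh}, and for certain del Pezzo varieties \cite{DP}. All of these results use some special structure on $X$, such as a group action or a family of rational curves. We show that for Question~\ref{mainquestion} no such structure is needed.

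Recall that a field $k$ is {\em large} (\cite{Po}) if every smooth connected $k$-variety with a rational point has a Zariski dense set of rational points. The fields $\C$, $\R$, $\Q_p$ and $\C((x))$, and their finite extensions, are large and have infinite transcendence degree over $\Q$. Our main result is the following.

\begin{thmA}
Let $k$ be a large field of characteristic zero and infinite transcendence degree over $\Q$, and let $K$ be the function field of a curve over $k$. Let $S$ be a finite, possibly empty, set of places of $K$. Let $X$ be a smooth variety over $K$, and let $Z\subset X$ be closed of codimension at least two. If $X$ satisfies strong approximation off $S$, then so does $X-Z$.
\end{thmA}

Taking $k=\C$ answers Question~\ref{mainquestion} in full. We deduce this from Theorem~\ref{sieve}, which only requires the rational points to be dense in some adelic open set, and which also makes the approximating points transverse to a given divisor. The method applies as well to the approximation property introduced by Forstneri\v{c} and L\'arusson in \cite{FL}.

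\begin{thmB}
Let $X$ be a smooth complex variety that is algebraically Oka-1, and let $Z\subset X$ be a Zariski closed subset of codimension at least two. Then $X-Z$ is algebraically Oka-1.
\end{thmB}

An integral point of $X$ is a section of a model of $X$, and a section with sufficiently positive normal bundle can be moved off $Z$. The difficulty is to find such a section when nothing is known about $X$ except strong approximation. We choose a finitely generated field $k_0\subset k$ over which the approximation problem is defined. We then impose one more local condition: at an auxiliary place, the first few Taylor coefficients of the section are to be algebraically independent over $k_0$. Differentiating such a section along the derivations of $k/k_0$ produces normal vector fields with arbitrary jets at that place, and this forces the normal bundle to be positive. The derivations are essential to the argument, which says nothing about number fields, global function fields, or $\overline{\Q}(t)$.

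Section 2 fixes notation and contains two lemmas, on models and on vector bundles. Section 3 proves that sections with generic jets are free, which is the main step. In section 4 we deform free sections, and in section 5 we prove Theorem~\ref{purity}. Section 6 derives a fibration theorem and a birational invariance property for strong approximation. Theorem~\ref{oka} is proved in section 7.

\section{Preliminaries}

All fields have characteristic zero. A variety is a separated scheme of finite type over a field; it need not be quasi-projective. Throughout, $B$ is a smooth, projective, geometrically connected curve of genus $g$ over a field $k$, and $K=k(B)$. The places of $K$ are the closed points of $B$. For a place $v$, we write $K_v$ for the completion, $\Osh_v$ for its valuation ring, and $\m_v$ for the maximal ideal. The support of a divisor $A$ is denoted by $|A|$.

Let $X$ be a smooth variety over $K$, and let $T$ be a finite set of places. A {\em smooth model} of $X$ over $B-T$ is a smooth separated morphism of finite type $\cX\to B-T$ with generic fibre $X$. A point of $X(K)$ that lies in $\cX(\Osh_v)$ for every $v\notin T$ is the same thing as a section of $\cX\to B-T$.

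Let $\Ad$ be the ring of adeles of $K$ away from a finite set $S$. The topology on $X(\Ad)$ has a basis consisting of the sets
\begin{equation}\label{basic}
W=\prod_{v\in T-S}W_v\times\prod_{v\notin T}\cX(\Osh_v),
\end{equation}
where $T\supset S$ is finite, $\cX$ is a smooth model over $B-T$, and each $W_v\subset X(K_v)$ is open. We can enlarge $T$ without changing $W$, by putting $W_v=\cX(\Osh_v)$ at the new places.

\begin{dfn}
The variety $X$ satisfies {\em strong approximation off $S$} if $X(K)$ is dense in $X(\Ad)$.
\end{dfn}

In \cite{Bo}, density is required only when $X(K_v)\neq\emptyset$ for all $v\in S$. If $X-Z$ has this last property then so does $X$, so Theorem~\ref{purity} implies the same statement with that convention.

For a section $s$ of a smooth morphism $\cY\to B$, we write $N_s=s^*T_{\cY/B}$ for its normal bundle.

\begin{dfn}
Let $A$ be an effective divisor on $B$. A section $s$ of a smooth morphism $\cY\to B$ is {\em $A$-free} if $H^1(B_{\kbar},N_s(-A-b))=0$ for every $b\in B(\kbar)$.
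\end{dfn}

Suppose that $B=B_0\otimes_{k_0}k$ for a subfield $k_0\subset k$. We say that a place of $K$ is {\em defined over $k_0$} if it is the base change of a closed point of $B_0$. Any divisor supported at such places is then the base change of a divisor on $B_0$.

An integral point may have poles along $S$. Our first lemma absorbs these poles into the model. The new model depends on the point, but its field of definition does not.

\begin{lem}\label{model}
Assume that $B$, each place in a finite set $S$, and a smooth model $\cX\to B-S$ are defined over a subfield $k_0\subset k$. Let $s\colon B-S\to\cX$ be a section defined over $k$. Then there is a smooth model $\cY\to B$, defined over $k_0$ and equal to $\cX$ over $B-S$, such that $s$ extends to a section of $\cY\to B$.
\end{lem}

\begin{proof}
We use the subscript $0$ for objects over $k_0$, and drop it after base change to $k$. By Nagata's theorem (see \cite{Co}), $\cX_0$ is a dense open subscheme of a reduced scheme $P_0$ that is proper over $B_0$. Let $I$ be the ideal sheaf of $P_0-\cX_0$. By properness, $s$ extends to a section of $P\to B$. Along this section $I$ generates the ideal $\Osh_B(-F)$, where $F$ is an effective divisor supported on $S$. By the assumption on $S$, the divisor $F$ comes from a divisor $F_0$ on $B_0$.

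Let $P_0'\to P_0$ be the blowup of the ideal
\[J=I+\Osh_{B_0}(-F_0)\cdot\Osh_{P_0}.\]
The ideal $J\Osh_{P_0'}$ is invertible and contains $I\Osh_{P_0'}$, so $I\Osh_{P_0'}=I'\cdot J\Osh_{P_0'}$ for some ideal sheaf $I'$. Let $Q_0\subset P_0'$ be the complement of the zero locus of $I'$. Over $B_0-S_0$ the ideal $J$ is trivial, so $Q_0$ coincides there with $\cX_0$. The section $s$ extends to a section of $P'\to B$. Along it, $I$ and $J$ both generate $\Osh_B(-F)$, and therefore $I'$ generates $\Osh_B$. Thus the extended section lies in $Q$.

By \cite{Hi}, there is a proper morphism $R_0\to Q_0$, with $R_0$ smooth over $k_0$, which is an isomorphism over $\cX_0$. Using properness once more, we lift $s$ to a section of $R\to B$. Both $R$ and $B$ are smooth over $k$, and the differential of $R\to B$ is surjective along any section. Hence $s$ lies in the smooth locus of $R\to B$, and we may take $\cY_0$ to be the smooth locus of $R_0\to B_0$.
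\end{proof}

The second lemma converts information at one place into information at every place.

\begin{lem}\label{bundle}
Let $E$ be a vector bundle on $B$, and let $w$ be a place. If the map $H^0(B,E)\to E\otimes\Osh_w/\m_w^{2g+1}$ is surjective, then $H^1(B_{\kbar},E(-b))=0$ for every $b\in B(\kbar)$.
\end{lem}

\begin{proof}
After replacing $w$ by a geometric point above it, we may assume that $k=\kbar$. Suppose that $H^1(B,E(-b))\neq 0$. Serre duality gives a nonzero map $E\to\omega_B(b)$, whose image is a line bundle $L$ of degree at most $2g-1$. Since $L$ is a quotient of $E$, the map $H^0(B,L)\to L\otimes\Osh_w/\m_w^{2g+1}$ is surjective. This gives
\[2g+1\leq h^0(B,L)\leq\deg L+1\leq 2g,\]
a contradiction.
\end{proof}

\section{Sections with generic jets}

In this section we work with the following data:
\begin{enumerate}
\item a finite set $S$ of places, a smooth model $\cX\to B-S$, and a section $\sigma\colon B-S\to\cX$;
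\item an effective divisor $A$ on $B-S$, and a place $w\notin S\cup|A|$;
\item functions $y_1,\ldots,y_n$ that generate the ideal of $\sigma(B-S)$ near $\sigma(w)$, where $n$ is the relative dimension of $\cX$ along $\sigma$.
\end{enumerate}

The differentials $dy_i$ form a basis of $\Omega_{\cX/B}$ at $\sigma(w)$, so the $y_i$ define an \'etale map from a neighbourhood of $\sigma(w)$ to $\A^n_B$. By Hensel's lemma, they induce a homeomorphism
\begin{equation}\label{disc}
\{x\in\cX(\Osh_w)\mid x\equiv\sigma \bmod \m_w\}\longrightarrow\m_w^{\oplus n}.
\end{equation}

Let $k_0\subset k$ be a subfield over which $B$ and all of these data are defined, including each individual place in $S\cup|A|\cup\{w\}$. There is always such a field that is finitely generated over $\Q$. Choose functions $e_1,\ldots,e_r\in\m_w$, coming from $B_0$, whose classes form a $k$-basis of $\m_w/\m_w^{2g+2}$.

\begin{thm}\label{generic}
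Let $s\colon B-S\to\cX$ be a section that agrees with $\sigma$ on the subscheme $A+w$. Write
\[s^*y_i\equiv\sum_{j=1}^r c_{ij}e_j\pmod{\m_w^{2g+2}},\qquad c_{ij}\in k.\]
If the $nr$ elements $c_{ij}$ are algebraically independent over $k_0$, then there is a smooth model $\cY\to B$, equal to $\cX$ over $B-S$, such that $s$ extends to an $A$-free section of $\cY\to B$.
\end{thm}

Differentiating points along derivations of the ground field is an old technique, going back at least to Manin \cite{Ma}. The idea that approximation over a big enough constant field forces positivity is also present in the known fact that, over $\C$, weak approximation for a smooth projective variety implies rational connectedness (see \cite{Ha}).

\begin{proof}
Let $\pi\colon\cY\to B$ be the model given by Lemma~\ref{model}, and write $s$ again for the extended section. Thus $\cY=\cY_0\otimes_{k_0}k$ and $B=B_0\otimes_{k_0}k$, and $\pi$ is defined over $k_0$.

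Let $\delta\colon k\to k$ be a derivation that vanishes on $k_0$. Then $1\otimes\delta$ defines derivations $\delta_{\cY}$ of $\Osh_{\cY}$ and $\delta_B$ of $\Osh_B$. They annihilate functions defined over $k_0$, they preserve ideals defined over $k_0$, and they commute with pullback along morphisms defined over $k_0$. For a local function $h$ on $\cY$, put
\[\theta_\delta(h)=\delta_B(s^*h)-s^*(\delta_{\cY}h).\]
This map is additive and satisfies
\[\theta_\delta(hh')=s^*h\cdot\theta_\delta(h')+s^*h'\cdot\theta_\delta(h).\]
For a local function $u$ on $B$, we have $\theta_\delta(\pi^*u)=\delta_Bu-s^*\pi^*\delta_Bu=0$. Therefore $\theta_\delta$ defines an $\Osh_B$-linear map $s^*\Omega_{\cY/B}\to\Osh_B$. In other words, it is a global section of $N_s$, regular on all of $B$, including the places of $S$.

Next, let $\mathcal{I}$ be the ideal of $A+w$, and let $h$ be a function defined near a point of $s(|A+w|)$. The maps $s^*$ and $\sigma^*$ agree modulo $\mathcal{I}$, and $\delta_B$ preserves $\mathcal{I}$. Since $\sigma$ is defined over $k_0$, we get
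\[\theta_\delta(h)\equiv\delta_B(\sigma^*h)-\sigma^*(\delta_{\cY}h)=0\pmod{\mathcal{I}}.\]
Hence $\theta_\delta$ is a global section of $E=N_s(-A-w)$.

Evaluation on $y_1,\ldots,y_n$ identifies $E\otimes\Osh_w/\m_w^{2g+1}$ with $(\m_w/\m_w^{2g+2})^{\oplus n}$. The functions $y_i$ and $e_j$ and the place $w$ are defined over $k_0$, so
\[\theta_\delta(y_i)=\delta_B(s^*y_i)\equiv\sum_{j=1}^r\delta(c_{ij})\,e_j\pmod{\m_w^{2g+2}}.\]
The $c_{ij}$ are part of a transcendence basis of $k$ over $k_0$. As the characteristic is zero, we can choose $\delta$ so that the $\delta(c_{ij})$ are any given elements of $k$. It follows that
\[H^0(B,E)\longrightarrow E\otimes\Osh_w/\m_w^{2g+1}\]
is surjective. By Lemma~\ref{bundle}, $H^1(B_{\kbar},E(-b))=0$ for all $b\in B(\kbar)$. The inclusion $E(-b)\subset N_s(-A-b)$ has torsion cokernel, so $H^1(B_{\kbar},N_s(-A-b))$ vanishes as well.
\end{proof}

\section{Deformations of free sections}

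A general deformation of a free rational curve misses a given subset of codimension two \cite[II.3.7]{Ko}. The same dimension count is used for sections in \cite[Lemma 5.1]{MR}, and there is a related deformation argument in \cite[\S4]{Bo}. We need a version that keeps finitely many jets fixed and assumes no projectivity, so we give the details.

We say that a section $s$ is {\em transverse} to a divisor $\cD$ over an open subset of $B$ if, on that open subset, the scheme $s^{-1}(\cD)$ is finite (possibly empty) and reduced.

\begin{lem}\label{deform}
Let $\cY\to B$ be a smooth model, $A$ an effective divisor on $B$, and $s$ an $A$-free section. Let $\cZ\subset\cY$ be closed of codimension at least two, and let $\cD\subset\cY$ be a reduced effective divisor, possibly empty. Then there are a smooth connected $k$-variety $M$, a point $m_0\in M(k)$, a family $(s_m)_{m\in M}$ of sections of $\cY\to B$, and a dense open subset $M^\circ\subset M$ with the following properties:
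\begin{enumerate}
\item $s_{m_0}=s$, and every $s_m$ agrees with $s$ on the subscheme $A$.
\item For $m\in M^\circ$, the section $s_m$ is disjoint from $\cZ$ and transverse to $\cD$ over $B-|A|$.
\end{enumerate}
\end{lem}

\begin{proof}
By a theorem of Artin \cite[\S6]{Ar}, the Hilbert functor of proper subschemes of the variety $\cY$ is represented by a separated algebraic space, locally of finite type over $k$. The sections of $\cY\to B$ form an open subspace of it, and those that agree with $s$ on $A$ form a closed subspace $\Sigma$ of the space of sections. By \cite[II.6.4]{Kn}, there is an \'etale morphism $M\to\Sigma$ from an affine $k$-variety, and a point $m_0\in M(k)$ mapping to $[s]$. (If $\cY$ is quasi-projective, then $\Sigma$ is a scheme and $M$ may be taken to be an open neighbourhood of $[s]$.) Pulling back the universal section gives a family satisfying (a).

The set of $(m,b)\in M\times B$ with $H^1(N_{s_m}(-A-b))\neq0$ is closed, by semicontinuity. Its image in $M$ is closed because $B$ is proper, and does not contain $m_0$. After shrinking $M$, we may therefore assume that $M$ is connected and that every $s_m$ is $A$-free.

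Since $\cY\to B$ is smooth, the tangent space to $M$ at a geometric point $m$ is $H^0(N_{s_m}(-A))$, and the obstructions lie in $H^1(N_{s_m}(-A))$. The latter group is a quotient of $H^1(N_{s_m}(-A-b))=0$, so $M$ is smooth. Now consider the morphism
\[\ev\colon M\times(B-|A|)\longrightarrow\cY,\qquad (m,b)\longmapsto s_m(b).\]
Its differential in the direction of $M$ is the evaluation map from $H^0(N_{s_m}(-A))$ to the fibre of $N_{s_m}$ at $b$. This map is surjective because $H^1(N_{s_m}(-A-b))=0$. As $\ev$ is a morphism over $B$, its full differential is surjective too. Thus $\ev$ is smooth.

It follows that $\ev^{-1}(\cZ)$ has codimension at least two in a variety of dimension $\dim M+1$, so its image in $M$ is not dense. It also follows that $\ev^{-1}(\cD)$ is a reduced divisor. Its generic fibre over $M$ is finite and reduced, and hence \'etale. So $\ev^{-1}(\cD)\to M$ is \'etale over some dense open subset of $M$. We obtain $M^\circ$ by removing from this open subset the closure of the image of $\ev^{-1}(\cZ)$.
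\end{proof}

\section{Purity}

We now combine the results of the last two sections.

\begin{thm}\label{sieve}
Assume that $k$ is large and has infinite transcendence degree over $\Q$. Let $X$ be a smooth variety over $K$, and let
\[W=\prod_{v\in T-S}W_v\times\prod_{v\notin T}\cX(\Osh_v)\]
be a nonempty open subset of $X(\Ad)$, as in \eqref{basic}, that is contained in the closure of $X(K)$. Let $\cZ\subset\cX$ be closed of codimension at least two, and let $\cD\subset\cX$ be a reduced effective divisor, possibly empty. Then there is a point of $X(K)$ in $W$ whose section $B-T\to\cX$ is disjoint from $\cZ$ and transverse to $\cD$.
\end{thm}

For example, if $\cZ$ is cut out by two functions and $\cD$ by a third, then away from $T$ the values of the first two are coprime and the value of the third is squarefree.

\begin{proof}
By hypothesis $W$ contains a point of $X(K)$, which gives a section $\sigma$ of $\cX$ over $B-T$. Apply Lemma~\ref{model} with $k_0=k$ and with $T$ in place of $S$, and restrict the result to $B-S$. This extends $\cX$ to a smooth model over $B-S$, and $\sigma$ to a section of it. We keep the names $\cX$ and $\sigma$ for these extensions.

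For $v\in T-S$, the congruence classes of $\sigma$ modulo powers of $\m_v$ form a basis of neighbourhoods of $\sigma$ in $X(K_v)$. So there is an integer $a_v\geq1$ such that
\[W_v'=\{x\in\cX(\Osh_v)\mid x\equiv\sigma\bmod\m_v^{a_v}\}\]
is contained in $W_v$. Put $A=\sum_{v\in T-S}a_v\,v$.

Pick a place $w\notin T$. As in section 3, choose functions $y_1,\ldots,y_n$, a finitely generated field of definition $k_0$, and functions $e_1,\ldots,e_r$. The field $k$ has infinite transcendence degree over $k_0$, so it contains $nr$ elements $c_{ij}$ that are algebraically independent over $k_0$. Let $W_w'$ be the set of $x\in\cX(\Osh_w)$ such that $x\equiv\sigma\bmod\m_w$ and
\[y_i(x)\equiv\sum_{j=1}^r c_{ij}e_j\pmod{\m_w^{2g+2}}\qquad\mbox{for }1\leq i\leq n.\]
By \eqref{disc}, this set is open and nonempty. Therefore
\[\prod_{v\in T-S}W_v'\times W_w'\times\prod_{v\notin T\cup\{w\}}\cX(\Osh_v)\]
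is a nonempty open subset of $W$. Using the hypothesis a second time, we find a point of $X(K)$ in it.

This point is a section $s\colon B-S\to\cX$ satisfying the assumptions of Theorem~\ref{generic}. Hence it extends to an $A$-free section of a smooth model $\cY\to B$ that is equal to $\cX$ over $B-S$. Apply Lemma~\ref{deform} to $s$ and to the closures of $\cZ$ and $\cD$ in $\cY$. The resulting variety $M$ is smooth and connected and has a $k$-point. Since $k$ is large, there is a point $m\in M^\circ(k)$.

The section $s_m$ defines a point of $X(K)$ that lies in $\cX(\Osh_v)$ for every $v\notin S$. It agrees with $s$, and hence with $\sigma$, on $A$, so it lies in $W_v'\subset W_v$ for every $v\in T-S$. Thus it belongs to $W$. Since $|A|\subset T$, it is disjoint from $\cZ$ and transverse to $\cD$ over $B-T$.
\end{proof}

\begin{thm}\label{purity}
Let $k$ be a large field of characteristic zero and infinite transcendence degree over $\Q$, and let $K$ be the function field of a curve over $k$. Let $S$ be a finite, possibly empty, set of places of $K$. Let $X$ be a smooth variety over $K$, and let $Z\subset X$ be closed of codimension at least two. If $X$ satisfies strong approximation off $S$, then so does $X-Z$.
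\end{thm}

\begin{proof}
Put $U=X-Z$. Choose a smooth model $\cX$ of $X$ over a dense open subset of $B$, and let $\cZ$ be the closure of $Z$ in $\cX$. Then $\cZ$ has codimension at least two, and $\cU=\cX-\cZ$ is a smooth model of $U$. Every nonempty open subset of $U(\Ad)$ contains a nonempty set of the form
\[W^-=\prod_{v\in T-S}W_v\times\prod_{v\notin T}\cU(\Osh_v),\]
with $T$ sufficiently large and each $W_v$ open in $U(K_v)$. The set
\[W=\prod_{v\in T-S}W_v\times\prod_{v\notin T}\cX(\Osh_v)\]
is nonempty and open in $X(\Ad)$, and by assumption it is contained in the closure of $X(K)$. Theorem~\ref{sieve} gives a point of $X(K)$ in $W$ whose section misses $\cZ$ over $B-T$. That point belongs to $U(K)$ and lies in $W^-$.
\end{proof}

\section{Fibrations and birational maps}

In this section, $k$ is algebraically closed and of infinite transcendence degree over $\Q$. We use three standard facts. First, a smooth morphism induces an open map on $K_v$-points. Second, a nonempty open set of $K_v$-points of a smooth geometrically integral variety is Zariski dense. Third, a smooth model that surjects onto $B-T$ has an $\Osh_v$-point for every $v\notin T$, by Hensel's lemma.

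The fibration method of \cite[Proposition 3.1]{CTX}, adapted to $K$ in \cite[\S2]{Bo}, applies to smooth morphisms whose geometric fibres are integral. With Theorem~\ref{purity} in hand, the same argument needs only a condition in codimension one, and reducible fibres are allowed.

\begin{thm}\label{fibration}
Let $f\colon X\to Y$ be a dominant morphism of smooth, geometrically integral varieties over $K$. Assume the following:
\begin{enumerate}
\item $Y$ satisfies strong approximation off $S$.
\item There is a dense open subset $V\subset Y$ such that $f^{-1}(y)$ satisfies strong approximation off $S$ for every $y\in V(K)$.
\item Every codimension one point of $Y$ is the image of a point at which $f$ is smooth.
\end{enumerate}
Then $X$ satisfies strong approximation off $S$, and so does the complement of any closed subset of $X$ of codimension at least two.
\end{thm}

\begin{proof}
Let $X^\circ$ be the smooth locus of $f$, and let $Y^\circ=f(X^\circ)$. This is an open subset of $Y$, and by (c) its complement has codimension at least two. By (a) and Theorem~\ref{purity}, $Y^\circ$ satisfies strong approximation off $S$. By generic smoothness, we may shrink $V$ so that $f^{-1}(V)\subset X^\circ$.

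Let $W\subset X(\Ad)$ be a nonempty open set as in \eqref{basic}. After enlarging $T$, we may assume that $T\neq S$ and that $X^\circ\to Y^\circ$ spreads out to smooth surjective morphisms of models
\[\cX^\circ\longrightarrow\cY^\circ\longrightarrow B-T,\]
with $\cX^\circ$ open in $\cX$. After shrinking the $W_v$, we may assume that they are contained in $f^{-1}(V)(K_v)$. Then
\[\prod_{v\in T-S}f(W_v)\times\prod_{v\notin T}\cY^\circ(\Osh_v)\]
is nonempty and open in $Y^\circ(\Ad)$, so it contains a point $y\in Y^\circ(K)$. Since $T\neq S$, this point lies in $V(K)$.

Let $\cX_y^\circ$ be the pullback of $\cX^\circ$ along the section $y\colon B-T\to\cY^\circ$. It is a smooth model of $f^{-1}(y)$ that surjects onto $B-T$. Hence
\[\prod_{v\in T-S}\bigl(W_v\cap f^{-1}(y)(K_v)\bigr)\times\prod_{v\notin T}\cX_y^\circ(\Osh_v)\]
is a nonempty adelic open subset of $f^{-1}(y)$. By (b) it contains a $K$-point, and this point lies in $W$. The last assertion follows from another application of Theorem~\ref{purity}.
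\end{proof}

Suppose, for instance, that $S\neq\emptyset$. Then (a) holds for $Y=\A^m$. By \cite{CT} and \cite{CZ}, condition (b) holds if the generic fibre of $f$ is a homogeneous space of a connected semisimple group, or the complement of a smooth hyperplane section in a smooth complete intersection of type $(d_1,\ldots,d_c)$ in $\PP^n$ with $\sum d_i^2\leq n$.

Strong approximation is not a birational invariant, as the example $\G_m\subset\A^1$ shows. The next corollary says that it can only be lost by deleting divisors.

\begin{cor}\label{birational}
Let $\phi\colon X\dashrightarrow X'$ be a birational map of smooth, geometrically integral varieties over $K$ that is defined outside a closed subset of $X$ of codimension at least two. If $X$ satisfies strong approximation off $S$, then so does $X'$. In particular, strong approximation off $S$ is invariant under isomorphisms in codimension one.
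\end{cor}

\begin{proof}
By Theorem~\ref{purity}, the domain of definition $U$ of $\phi$ satisfies strong approximation off $S$. Let $W\subset X'(\Ad)$ be a nonempty open set as in \eqref{basic}, defined using a model $\cX'$. After enlarging $T$, the morphism $U\to X'$ extends to a morphism $\cU\to\cX'$, where $\cU$ is a smooth model that surjects onto $B-T$. Each $W_v$ meets the open set over which $\phi$ is an isomorphism. Therefore
\[\prod_{v\in T-S}\phi^{-1}(W_v)\times\prod_{v\notin T}\cU(\Osh_v)\]
is nonempty and open in $U(\Ad)$. It contains a point of $U(K)$, whose image lies in $W$.
\end{proof}

\section{Application to algebraic approximation of holomorphic maps}

We now take $k=\C$. A compact subset $L$ of a smooth affine curve $R$ is {\em Runge} if $R-L$ has no relatively compact component. Following \cite[Definition 1.5]{FL}, a smooth complex variety $X$ is {\em algebraically Oka-1} if it has the following property. Suppose given a smooth affine curve $R$, a Runge compact set $L\subset R$, an effective divisor $A$ supported in $L$, and a continuous map $f\colon R\to X$ that is holomorphic near $L$. Then there are morphisms $R\to X$ that are homotopic to $f$, agree with $f$ on the subscheme $A$, and are arbitrarily close to $f$ uniformly on $L$.

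\begin{thm}\label{oka}
Let $X$ be a smooth complex variety that is algebraically Oka-1, and let $Z\subset X$ be a Zariski closed subset of codimension at least two. Then $X-Z$ is algebraically Oka-1.
\end{thm}

\begin{proof}
Let $R$, $L$, $A$ and $f\colon R\to X-Z$ be as in the definition. Write $R=B-S$, and regard maps $R\to X$ as sections of $\cX=X\times R$. By assumption there is an algebraic section $\sigma$ that is homotopic to $f$ in $X$, agrees with $f$ on $A$, and is close to $f$ on $L$.

Pick $w\in R-L$. Choose $y_i$, a finitely generated field $k_0$, and $e_j$ as in section 3, and choose $c_{ij}\in\C$ algebraically independent over $k_0$. The $y_i$ are holomorphic fibre coordinates on $\cX$ near $\sigma(w)$, in which $\sigma$ is the zero section. Let $\chi\colon R\to[0,1]$ be a continuous function that is equal to $1$ near $w$ and is supported in a small disc around $w$ disjoint from $L$. If the disc is small enough, the equations $y_i=\chi\sum_jc_{ij}e_j$ define a continuous section over it. Extend this section by $\sigma$ to a continuous section $f_1$ over $R$. Scaling $\chi$ to zero shows that $f_1$ is homotopic to $\sigma$.

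The section $f_1$ is holomorphic near $L\cup\Delta$, where $\Delta$ is a smaller closed disc around $w$, and $L\cup\Delta$ is Runge. Apply the assumption on $X$ to $f_1$, to $L\cup\Delta$, and to the divisor $A+(2g+2)w$. We obtain an algebraic section $s$ that is homotopic to $f$ in $X$, is close to $f$ on $L$, and satisfies the hypotheses of Theorem~\ref{generic}.

Let $\cY$ be the model provided by that theorem, and apply Lemma~\ref{deform} to the closure of $Z\times R$ in $\cY$. The set $M^\circ(\C)$ is dense in the connected complex manifold $M(\C)$. For $m\in M^\circ(\C)$ close enough to $m_0$, the morphism $s_m\colon R\to X$ is therefore close to $f$ on $L$, agrees with $f$ on $A$, and is homotopic to $f$ in $X$. It misses $Z$ over $R-|A|$ by the choice of $m$, and over $|A|$ because $f$ does.

It remains to move the homotopy into $X-Z$. The curve $R$ deformation retracts onto a finite graph, and $Z$ has real codimension at least four. By general position, two maps from a graph to $X-Z$ that are homotopic in $X$ are homotopic in $X-Z$. Hence $s_m$ and $f$ are homotopic in $X-Z$.
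\end{proof}

Forstneri\v{c} and L\'arusson prove that every simply connected, algebraically elliptic manifold is algebraically Oka-1 \cite[Theorem 4.1]{FL}. By Theorem~\ref{oka}, the same is true of the complement of any algebraic subset of codimension at least two in such a manifold.

\end{document}
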